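\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\Gr}{\mathsf G}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Imag}{\operatorname{Im}}

\begin{document}

\title{L\"uck approximation for arbitrary local systems and\\
dimension of character varieties of two and three-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove L\"uck's approximation theorem for two and three-orbifolds with arbitrary complex
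local coefficients. Along any sequence of finite coverings that converges to the universal
covering in the sense of Benjamini and Schramm, the normalized twisted Betti numbers tend to
the $L^2$-Betti numbers. The convergence is uniform over all local systems on the coverings,
of any rank, unitary or not. It follows that every component of the variety of characters of
the covering, in every semisimple group, has the dimension predicted by the Euler
characteristic, up to an error that is sublinear in the degree. For hyperbolic 3-orbifolds of
finite volume the dimension is thus sublinear in the volume, for instance in congruence towers.
The same holds for arithmetic hyperbolic orbifolds of simplest type in higher dimensions.
\end{abstract}

\section{Introduction}

Let $\OO$ be a compact connected orbifold of dimension two or three and let $G$ be a
nontrivial connected complex semisimple group. We study the dimension of the irreducible
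components of
$$
R(\OO,G)=\hom(\pi_1(\OO),G)\qquad\textrm{ and }\qquad X(\OO,G)=R(\OO,G)/\!\!/G .
$$
For an orientable hyperbolic 3-orbifold, Porti \cite{Porti} proved that the canonical component
of $X(\OO,G)$ has half the dimension of $X(\partial\OO,G)$. Extending work of Thurston and of
Falbel and Guilloux \cite{FG}, he also proved that this number bounds from below the dimension
of the other components, under genericity assumptions. It does not bound it from above: he finds
components for the figure eight knot in $\mathrm{SL}(n,\C)$ whose dimension is of order $n^2$,
instead of $n-1$. Our purpose is to control the excess in deep finite coverings of $\OO$,
for all components and all groups $G$ at once.

A sequence of finite index subgroups $\Gamma_j<\Gamma$ is a \emph{Farber sequence} if, for every
$\gamma\in\Gamma\setminus\{1\}$, the proportion of points of $\Gamma/\Gamma_j$ fixed by $\gamma$
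tends to zero. We use the same name for the associated coverings. The condition says that they
converge to the universal covering in the sense of Benjamini and Schramm. Every decreasing chain
of normal subgroups with trivial intersection is a Farber sequence, but we do not require the
subgroups to be normal or nested.

We call $\OO$ \emph{admissible} if $\pi_1(\OO)$ is infinite and $\OO$ is finitely covered by an
aspherical manifold. For instance, this is the case when $\pi_1(\OO)$ is infinite and the interior
of $\OO$ is hyperbolic, of finite or infinite volume. The orbifold Euler characteristic is denoted
by $\chi(\OO)\in\mathbb Q$.

\begin{Theorem}
\label{thm:dim}
Let $\OO$ be an admissible orbifold of dimension two or three and let $\OO_j\to\OO$ be a Farber
sequence of coverings, of degree $d_j$. For each $j$, let $G_j$ be any nontrivial connected complex
semisimple group and let $Y_j$ be any irreducible component of $X(\OO_j,G_j)$ or of $R(\OO_j,G_j)$.
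Then
$$
\lim_{j\to\infty}\frac{\dim Y_j}{d_j\dim G_j}=-\chi(\OO).
$$
\end{Theorem}

For an orientable 3-orbifold $\chi(\OO)=\frac12\chi(\partial\OO)$, so the formula of half the boundary
holds asymptotically for \emph{every} component, with no hypothesis on its representations. When $\OO$ is
a hyperbolic 3-orbifold of finite volume, the theorem reads
$$
\sup_G\frac{\dim X(\OO_j,G)}{\dim G}=o(\operatorname{vol}\OO_j).
$$

Theorem~\ref{thm:dim} is a consequence of our main result. Throughout the paper, a \emph{local system}
is a nonzero finite dimensional complex linear representation of the fundamental group, and the
cohomology of an admissible orbifold is that of its fundamental group.

\begin{Theorem}
\label{thm:main}
Let $\OO_j\to\OO$ be as in Theorem~\ref{thm:dim}. For any local systems $V_j$ on $\OO_j$,
$$
\lim_{j\to\infty}\frac{\dim H^i(\OO_j,V_j)}{d_j\dim V_j}=b_i^{(2)}(\pi_1(\OO))=
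\begin{cases}-\chi(\OO)&\textrm{if }i=1,\\ 0&\textrm{if }i\neq1.\end{cases}
$$
\end{Theorem}

For trivial coefficients this is the approximation theorem of L\"uck \cite{Luck94} and Farber
\cite{Farber}. For unitary $V_j$, which are also studied in \cite{Farber}, the upper bound is Kazhdan's
inequality. When all the $V_j$ are restrictions of a single representation of $\pi_1(\OO)$, the result
follows from theorems of Jaikin-Zapirain \cite{Jaikin} and of Boschheidgen and Jaikin-Zapirain \cite{BJ}.
These arguments use spectral measures of operators whose norms are bounded independently of $j$. There is
no such bound when $V_j$ runs over a variety of characters.

The closest earlier result is the recent \cite[Corollary~A.1]{Singer}. It treats arbitrary local systems
over any field, for virtually RFRS groups, but for subgroups that are deep in the profinite topology (or,
for RFRS groups, in the prosolvable topology). This leaves out congruence towers and general residual
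chains. Theorem~\ref{thm:main} requires only the geometric condition of the classical approximation theorem.

\medskip

We state two further consequences. In the first one the base of the covering is allowed to vary.

\begin{Corollary}
\label{cor:volume}
Given $v,\varepsilon>0$, there exists $r>0$ with the following property. If $M$ is a closed hyperbolic
3-manifold of injectivity radius at least $r$ that covers an orientable hyperbolic manifold of volume at
most $v$, then for every local system $V$ on $M$ and every $G$,
$$
\dim H^1(M,V)\leq\varepsilon\operatorname{vol}(M)\dim V
\qquad\textrm{ and }\qquad
\dim X(M,G)\leq\varepsilon\operatorname{vol}(M)\dim G.
$$
\end{Corollary}

The second one may be compared with the flexibility theorem of Kim and Pansu for surfaces of large
genus \cite{KP}.

\begin{Corollary}
\label{cor:dense}
Let $\OO_j\to\OO$ be as in Theorem~\ref{thm:dim}, with $\chi(\OO)<0$, and fix $G$. For $j$ large enough,
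every representation of $\pi_1(\OO_j)$ in $G$ is a limit of Zariski dense representations.
\end{Corollary}

In fact we prove approximation for every matrix over $\C\Gamma$, when $\Gamma$ is any virtually torsion
free group in Linnell's class (Theorem~\ref{thm:general}). This includes all free-by-cyclic groups and all
finitely generated 3-manifold groups. By using totally geodesic 3-manifolds, we also reach higher dimensions:

\begin{Theorem}
\label{thm:arith}
Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$, $n\geq3$, be an arithmetic lattice of simplest type and let
$\Gamma_j<\Gamma$ be a Farber sequence, of index $d_j$. Then
$$
\sup_V\frac{\dim H^1(\Gamma_j,V)}{\dim V}=o(d_j)
\qquad\textrm{ and }\qquad
\sup_G\frac{\dim X(\Gamma_j,G)}{\dim G}=o(d_j),
$$
where $V$ runs over all local systems of $\Gamma_j$.
\end{Theorem}

The proof of Theorem~\ref{thm:main} has two steps. First we bound the kernel of an operator on a graph with
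few short cycles, with constants that do not depend on the coefficients of the operator
(Proposition~\ref{prop:graph}). The missing bound on the norms is replaced by a Hermitian metric built from the
Green function of the covering tree. This settles the case of free groups. Then we pass from a normal subgroup
to a finite or cyclic extension, for instance from the fibre to a fibered 3-manifold. Here no estimate is
needed: after adding a free generator, the limit is a rank function on a simple ring that has only one rank
function.

The first step uses positivity, so we obtain nothing in positive characteristic. Neither do we bound the number
of generators of $\pi_1(\OO_j)$; the vanishing of the rank gradient \cite{AN} would be a stronger statement than
the case $\chi(\OO)=0$ of Theorem~\ref{thm:dim}. We do not know whether $r$ can be chosen independently of $v$ in
Corollary~\ref{cor:volume}.

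\medskip

Section~\ref{Section:reps} reduces the statements on dimension to bounds on cohomology, and
Section~\ref{Section:cohomology} reduces these bounds to a statement on ranks of matrices.
Free groups are treated in Section~\ref{Section:free} and extensions in Section~\ref{Section:ext}.
The results of this introduction are proved in Section~\ref{Section:orbifolds}.
We end with some examples in Section~\ref{Section:examples}.

\section{Varieties of representations and characters}
\label{Section:reps}

Let $\Lambda$ be a finitely presented group and $H$ a complex linear algebraic group, with Lie algebra
$\mathfrak h$. By Weil's theorem \cite{Weil}, the Zariski tangent space to the scheme $R(\Lambda,H)$ at $\rho$ is
the space of cocycles $Z^1(\Lambda,\mathfrak h)$, where $\Lambda$ acts by $\mathrm{Ad}\rho$. By obstruction theory,
the formal neighborhood of $\rho$ is defined in this space by at most $\dim H^2(\Lambda,\mathfrak h)$ equations,
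cf.~\cite{GM,Mazur}. Hence every irreducible component $Z$ that contains $\rho$ satisfies
\begin{equation}
\label{eqn:obstruction}
\dim Z^1(\Lambda,\mathfrak h)-\dim H^2(\Lambda,\mathfrak h)\leq\dim Z\leq\dim Z^1(\Lambda,\mathfrak h).
\end{equation}

\begin{Definition}
Let $a,b\geq0$. The group $\Lambda$ is of \emph{type $(a,b)$} if, for every local system $V$,
$$
\big|\dim Z^1(\Lambda,V)-a\dim V\big|\leq b\dim V\qquad\textrm{ and }\qquad\dim H^2(\Lambda,V)\leq b\dim V.
$$
\end{Definition}

\begin{Proposition}
\label{prop:type}
Assume that $\Lambda$ is of type $(a,b)$ and is generated by $k$ elements.
\begin{enumerate}[(a)]
\item Every component $Z$ of $R(\Lambda,G)$ satisfies $(a-2b)\dim G\leq\dim Z\leq(a+b)\dim G$.
\item Every component $Y$ of $X(\Lambda,G)$ satisfies $\dim Y\leq(a+b)\dim G$ and, if $a>0$,
$$
\dim Y\geq\Big(a-2b-2-\frac{k(3b+1)}{a}\Big)\dim G.
$$
\item If $a>(3b+1)\dim G$, then the Zariski dense representations are dense in $R(\Lambda,G)$ for the usual topology.
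\end{enumerate}
\end{Proposition}

\begin{proof}
From \eqref{eqn:obstruction} we get (a), the upper bound in (b), and
\begin{equation}
\label{eqn:subgroup}
\dim R(\Lambda,H)\leq(a+b)\dim H\qquad\textrm{for every algebraic subgroup }H<G.
\end{equation}

For the lower bound in (b) we have to allow for components without irreducible representations. Let $Z$ be a
component of $R(\Lambda,G)$ that maps onto $Y$; it is invariant by conjugation. For a parabolic subgroup $P$,
the set $G\cdot R(\Lambda,P)$ is closed, because $G/P$ is compact. Choose $P$ of minimal dimension, possibly $P=G$,
so that this set contains $Z$. Let $P=L\ltimes U$ be a Levi decomposition, so that $\dim P=\dim G-\dim U$. Let $Z_P$
be a component of $Z\cap R(\Lambda,P)$ such that $G\cdot Z_P$ is dense in $Z$. By (a) and \eqref{eqn:subgroup},
$$
(a-2b-1)\dim G\leq\dim Z_P\leq(a+b)(\dim G-\dim U),
$$
and therefore $\dim U\leq\frac{3b+1}{a}\dim G$.

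Let $\rho_L$ denote the projection to $L$ of $\rho\in Z_P$; it has the same character as $\rho$. There are finitely
many conjugacy classes of parabolic subgroups of $L$. So, by minimality of $P$, the representation $\rho_L$ is
irreducible in $L$ for $\rho$ in a dense open subset $Z_P^\circ\subset Z_P$. For these $\rho$ the $G$-orbit of $\rho_L$
is closed \cite{Richardson}, hence it is determined by the character. The fibres of $\rho\mapsto\rho_L$ have dimension
at most $k\dim U$. Thus the fibres of $Z_P^\circ\to Y$ have dimension at most $k\dim U+\dim G$, and (b) follows.

To prove (c), recall that a proper algebraic subgroup of $G$ is either reductive (perhaps not connected) or contained
in a proper parabolic subgroup. There are countably many conjugacy classes of reductive subgroups, since this holds for
the closed subgroups of a maximal compact subgroup \cite{Palais}. So the representations that are not Zariski dense lie
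in countably many sets $G\cdot R(\Lambda,H)$ with $H\neq G$. By \eqref{eqn:subgroup}, each of them has dimension at most
$$
\dim G+(a+b)(\dim G-1)<(a-2b)\dim G.
$$
We conclude with (a) and Baire's theorem.
\end{proof}

\section{Cohomology of coverings}
\label{Section:cohomology}

\subsection{Twisted approximation}

We need a class of representations that contains the induced ones and is stable under restriction to subgroups.

\begin{Definition}
A \emph{$\Gamma$-bundle} over a finite nonempty $\Gamma$-set $\Omega$ is a complex representation
$W=\bigoplus_{x\in\Omega}W_x$ of $\Gamma$ such that $\gamma W_x=W_{\gamma x}$ and all the $W_x$ have the same finite
positive dimension. A sequence of $\Gamma$-bundles $W_j$ over $\Omega_j$ is a \emph{Farber sequence} if, for every
$\gamma\neq1$, the proportion of points of $\Omega_j$ fixed by $\gamma$ tends to zero.
\end{Definition}

A $p\times q$ matrix $A$ over $\C\Gamma$ defines a linear map $A_W\colon W^q\to W^p$. It also defines an operator
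$\ell^2(\Gamma)^q\to\ell^2(\Gamma)^p$, and $\rk^{(2)}(A)$ denotes the von Neumann dimension of the closure of its image.
This number does not change when $\Gamma$ is replaced by a larger group.

\begin{Definition}
The group $\Gamma$ satisfies \emph{twisted approximation} if, for every Farber sequence of $\Gamma$-bundles $W_j$ and
every matrix $A$ over $\C\Gamma$,
$$
\lim_{j\to\infty}\frac{\operatorname{rank}A_{W_j}}{\dim W_j}=\rk^{(2)}(A).
$$
\end{Definition}

As a matrix involves finitely many elements of the group, this property passes to directed unions.

\emph{Linnell's class} $\mathcal C$ is the smallest class of groups that contains the free groups and is closed under
directed unions and under extensions with elementary amenable quotient. Elementary amenable groups are obtained from finite
and cyclic groups by extensions and directed unions \cite{Chou}, so in this definition it is enough to allow finite and
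infinite cyclic quotients. The class $\mathcal C$ is closed under subgroups and free products, and it contains all
3-manifold groups \cite{KL}, in particular all surface groups. For hyperbolic 3-manifolds this rests on the virtual fibering
theorems of Agol and Wise.

\begin{Theorem}
\label{thm:general}
Every virtually torsion free group in $\mathcal C$ satisfies twisted approximation.
\end{Theorem}

The proof occupies Sections~\ref{Section:free} and~\ref{Section:ext}.

\begin{Corollary}
\label{cor:betti}
Let $\Gamma\in\mathcal C$ have a finite index subgroup with a finite classifying space. For every Farber sequence of
$\Gamma$-bundles $W_j$ and every $i$,
$$
\lim_{j\to\infty}\frac{\dim H^i(\Gamma,W_j)}{\dim W_j}=b_i^{(2)}(\Gamma).
$$
\end{Corollary}

\begin{proof}
The group $\Gamma$ is virtually torsion free, and $\C$ has a resolution by finitely generated free $\C\Gamma$-modules. Hence
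$H^*(\Gamma,W)$ is the cohomology of a complex $W^{n_0}\to W^{n_1}\to\cdots$ whose differentials are given by fixed matrices
over $\C\Gamma$. The same matrices compute the $L^2$-cohomology.
\end{proof}

\subsection{Rank functions and division rings}

A \emph{(Sylvester) rank function} on a ring assigns a number $\rk(A)\geq0$ to each matrix, so that $\rk(0)=0$, $\rk(1)=1$,
$\rk(AB)\leq\min\{\rk A,\rk B\}$, and
$$
\rk\begin{pmatrix}A&C\\0&B\end{pmatrix}\geq\rk\begin{pmatrix}A&0\\0&B\end{pmatrix}=\rk A+\rk B.
$$
A division ring has a single rank function. We use two other examples.

The first one is $\rk^{(2)}$, which extends to a rank function on the algebra $\mathcal U(\Gamma)$ of operators affiliated to
the von Neumann algebra $\mathcal N(\Gamma)$. Let $\DD(\Gamma)$ be the division closure of $\C\Gamma$ in $\mathcal U(\Gamma)$, namely
the smallest subring that contains $\C\Gamma$ and is closed under taking inverses in $\mathcal U(\Gamma)$. An $m\times m$ matrix is
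called \emph{full} if it is not the product of an $m\times(m-1)$ and an $(m-1)\times m$ matrix. We quote the following facts; see also
\cite[Chapter~10]{LuckBook}.

\begin{Theorem}[\cite{Linnell,Cohn,Lewin}]
\label{thm:Linnell}
\leavevmode
\begin{enumerate}[(a)]
\item If $\Gamma\in\mathcal C$ is torsion free, then $\DD(\Gamma)$ is a division ring.
\item If $N$ is normal in $\Gamma$, then the subring of $\mathcal U(\Gamma)$ generated by $\DD(N)$ and $\Gamma$ is the crossed product
$\bigoplus_{q\in\Gamma/N}\DD(N)\tilde q$, where $\tilde q\in\Gamma$ is a lift of $q$.
\item If $F$ is free, then $\DD(F)$ is obtained from $\C F$ by universally inverting all full matrices. Furthermore, it embeds over $\C F$
in the division ring $\C((F))$ of Malcev--Neumann series, defined by a bi-invariant order on $F$.
\end{enumerate}
\end{Theorem}

For the second example, fix a Farber sequence of $\Gamma$-bundles $W_j$ and a non-principal ultrafilter $\omega$. The formula
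$$
\rk_\omega\big((A_j)_j\big)=\lim_\omega\frac{\operatorname{rank}A_j}{\dim W_j}
$$
defines a rank function on $\prod_j\operatorname{End}(W_j)$. Let $\MM$ be the quotient of this ring by the ideal of elements of rank
zero, and let $\pi\colon\C\Gamma\to\MM$ be the natural morphism. An $m\times m$ matrix over $\MM$ of rank $m$ is invertible, because an
endomorphism with kernel of dimension $c$ differs from an automorphism by a map of rank $c$. Twisted approximation means that
$\rk_\omega\circ\pi=\rk^{(2)}$ for every choice of $(W_j)$ and $\omega$.

\begin{Lemma}
\label{lem:extend}
If $\Gamma\in\mathcal C$ is torsion free and satisfies twisted approximation, then $\pi$ extends to a ring morphism $\DD(\Gamma)\to\MM$.
\end{Lemma}

\begin{proof}
This is a standard argument from \cite[Chapter~7]{Cohn}. Let $\Sigma$ be the set of square matrices over $\C\Gamma$ that are invertible over
$\DD(\Gamma)$. By hypothesis they are also invertible over $\MM$. Thus the universal localization $(\C\Gamma)_\Sigma$ maps to $\MM$, and it maps
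onto $\DD(\Gamma)$. By Cramer's rule, for each $x\in(\C\Gamma)_\Sigma$ some matrix $\operatorname{diag}(1,\dotsc,1,x)$ comes from a matrix over
$\C\Gamma$, up to invertible factors on both sides. Hence the two images of $x$ have the same rank. In particular, if $x$ vanishes in
$\DD(\Gamma)$, then it vanishes in $\MM$.
\end{proof}

\section{Graphs and free groups}
\label{Section:free}

\subsection{A uniform bound for kernels on graphs}

Let $\mathcal G$ be a finite graph, possibly disconnected and with loops or multiple edges. Each edge is counted with both orientations: $e$ goes
from $o(e)$ to $t(e)$, and its reverse is $\bar e\neq e$. Write $f\prec e$ when $t(f)=o(e)$ and $f\neq\bar e$. For an integer $r\geq1$, the edge $e$
is called \emph{$r$-thick} if the non-backtracking paths
$$
e_k\prec\dotsb\prec e_1\prec e_0=e,\qquad 0\leq k<r,
$$
have pairwise distinct first edges $e_k$, all lengths being considered together. Otherwise $e$ is \emph{$r$-thin}.

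Suppose that we are given a finite dimensional Hermitian space $E_x$ and a self-adjoint $H_x\in\operatorname{End}(E_x)$ for each vertex $x$, and maps
$H_e\colon E_{o(e)}\to E_{t(e)}$ with $H_{\bar e}=H_e^*$. They define a self-adjoint operator on $\bigoplus_xE_x$:
$$
(H\psi)_x=H_x\psi_x+\sum_{t(e)=x}H_e\psi_{o(e)}.
$$
The same formula defines a bounded self-adjoint operator $\widetilde H$ on the square summable sections over the universal coverings of the components of
$\mathcal G$.

\begin{Proposition}
\label{prop:graph}
If $\ker\widetilde H=0$, then for every $r\geq1$
$$
\dim\ker H\leq\sum_{e\ r\textrm{-thin}}\dim E_{o(e)}+\frac1r\sum_e\dim E_{o(e)}.
$$
\end{Proposition}

The right hand side does not depend on the coefficients of $H$. For the adjacency operator of a cycle of length $r$, minus a scalar, the bound is $2$
and it is attained.

The change of variables \eqref{eqn:u} below is a matrix version of the one used by Anantharaman and Sabri for quantum ergodicity \cite{AS}. The idea of
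bounding the rank of a sparse complex matrix in a metric adapted to its entries appears in \cite{BDWY}, where the metric comes from matrix scaling.

\begin{proof}
Let $\Delta\geq1$ bound the valences of $\mathcal G$. Fix $s>0$, that will tend to zero while $\mathcal G$, $H$ and $r$ stay fixed.

\smallskip
\emph{Step 1: Green functions.}
Let $\Gr_x\in\operatorname{End}(E_x)$ be the diagonal block of $(\widetilde H-is)^{-1}$ at a lift of $x$. Given $e$, remove a lift of $e$ from the covering
tree and restrict $\widetilde H$ to the half-tree that contains its origin. Let $\Gr_e\in\operatorname{End}(E_{o(e)})$ be the diagonal block, at this origin,
of the resolvent at $is$ of the restriction. By the Schur complement formula these blocks are invertible, and
\begin{equation}
\label{eqn:Schur}
\Gr_e^{-1}=H_{o(e)}-is-\sum_{f\prec e}H_f\Gr_fH_f^*,\qquad
\Gr_x^{-1}=H_x-is-\sum_{t(f)=x}H_f\Gr_fH_f^*.
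\end{equation}
Write $\Imag\Gr=(\Gr-\Gr^*)/2i$. For a diagonal block of a resolvent at $is$ it is positive definite, so we may set $P_e=(\Imag\Gr_e)^{1/2}$. Since
$\Imag\Gr=-\Gr\,\Imag(\Gr^{-1})\,\Gr^*$, \eqref{eqn:Schur} gives
\begin{equation}
\label{eqn:flux}
P_e^2=\Gr_e\Big(s+\sum_{f\prec e}H_fP_f^2H_f^*\Big)\Gr_e^*,\qquad
\Imag\Gr_x=\Gr_x\Big(s+\sum_{t(f)=x}H_fP_f^2H_f^*\Big)\Gr_x^*.
\end{equation}
The matrix $s\Imag\Gr_x$ is a diagonal block of $s^2(\widetilde H^2+s^2)^{-1}$. As $s\to0$, this operator converges strongly to the projection onto
$\ker\widetilde H=0$. Hence
\begin{equation}
\label{eqn:eta}
\eta=\max_x\|s\Imag\Gr_x\|\longrightarrow0\qquad\textrm{as }s\to0.
\end{equation}
We assume that $\eta<1$.

\smallskip
\emph{Step 2: the transfer operator.}
For $f\prec e$ put $S_{ef}=-P_e^{-1}\Gr_eH_fP_f$, and put $C_e=\sqrt s\,P_e^{-1}\Gr_e$. The first identity in \eqref{eqn:flux} becomes
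\begin{equation}
\label{eqn:rows}
\sum_{f\prec e}S_{ef}S_{ef}^*+C_eC_e^*=\operatorname{Id}.
\end{equation}
Define $S$ on $\mathcal E=\bigoplus_eE_{o(e)}$ by $(Sv)_e=\sum_{f\prec e}S_{ef}v_f$. By \eqref{eqn:rows}, $\|(Sv)_e\|^2\leq\sum_{f\prec e}\|v_f\|^2$, therefore
$\|S\|^2\leq\Delta$.

For a path $c=(e_k\prec\dotsb\prec e_0)$ set $S_c=S_{e_0e_1}\dotsm S_{e_{k-1}e_k}$. By \eqref{eqn:rows} and induction on $k$, we have
$\sum_cS_cS_c^*\leq\operatorname{Id}$, where $c$ runs over the paths with given $k$ and given $e_0=e$. Let
$$
T=\frac1r\sum_{k=0}^{r-1}S^k
$$
and let $\Pi$ be the orthogonal projection of $\mathcal E$ onto the summands of the $r$-thick edges. If $e$ is $r$-thick, then different paths contribute to
different blocks in the row $e$ of $T$. So the squared Hilbert--Schmidt norm of this row is at most $r^{-2}\cdot r\dim E_{o(e)}$, and
\begin{equation}
\label{eqn:HS}
\|\Pi T\|_{HS}^2\leq\frac1r\sum_e\dim E_{o(e)}.
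\end{equation}

\smallskip
\emph{Step 3: the kernel is almost fixed.}
Given $\psi\in\ker H$, define $v=v(\psi)\in\mathcal E$ by
\begin{equation}
\label{eqn:u}
P_ev_e=\psi_{o(e)}+\Gr_eH_e^*\psi_{t(e)}.
\end{equation}
At the vertex $y=o(e)$, the equation $H\psi=0$ reads $H_y\psi_y+H_e^*\psi_{t(e)}+\sum_{f\prec e}H_f\psi_{o(f)}=0$. Substituting
$\psi_{o(f)}=P_fv_f-\Gr_fH_f^*\psi_y$ and using \eqref{eqn:Schur}:
$$
(\Gr_e^{-1}+is)\psi_y+H_e^*\psi_{t(e)}+\sum_{f\prec e}H_fP_fv_f=0.
$$
After multiplying by $P_e^{-1}\Gr_e$, this is $v_e-(Sv)_e=-i\sqrt s\,C_e\psi_{o(e)}$. As $\|C_e\|\leq1$,
\begin{equation}
\label{eqn:error}
\|v-Sv\|^2\leq\Delta\,s\|\psi\|^2.
\end{equation}
The same substitution, made for all the edges that end at a vertex $x$, gives
$$
-\psi_x=\sum_{t(f)=x}(\Gr_xH_fP_f)v_f+(\sqrt s\,\Gr_x)(i\sqrt s\,\psi_x).
$$
By \eqref{eqn:flux}, the row $J$ formed by the blocks $\Gr_xH_fP_f$ and $\sqrt s\,\Gr_x$ satisfies $JJ^*=\Imag\Gr_x$. Hence
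$$
s\|\psi_x\|^2\leq\eta\Big(\sum_{t(f)=x}\|v_f\|^2+s\|\psi_x\|^2\Big),
$$
and summing over $x$ we get $s\|\psi\|^2\leq\frac{\eta}{1-\eta}\|v\|^2$. Thus the linear map $\psi\mapsto v(\psi)$ is injective. Furthermore, by
\eqref{eqn:error} and $\|S\|^2\leq\Delta$,
\begin{equation}
\label{eqn:almost}
\|v-Tv\|\leq\delta\|v\|,\qquad\textrm{where }\delta=r\Delta^{r/2}\Big(\frac{\Delta\eta}{1-\eta}\Big)^{1/2}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Let $K\subset\mathcal E$ be the space of those $v(\psi)$ that vanish on all $r$-thin edges. Then
$$
\dim K\geq\dim\ker H-\sum_{e\ r\textrm{-thin}}\dim E_{o(e)}.
$$
For $v\in K$ we have $\Pi v=v$, so \eqref{eqn:almost} gives $\|\Pi Tv\|\geq(1-\delta)\|v\|$. When $\delta<1$ it follows that
$(1-\delta)^2\dim K\leq\|\Pi T\|_{HS}^2$. By \eqref{eqn:eta}, $\delta\to0$ as $s\to0$, and the proposition follows from \eqref{eqn:HS}.
\end{proof}

\subsection{Free groups}

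To apply Proposition~\ref{prop:graph} we have to check its hypothesis. This is a case of the twisting theorems of \cite{KS,BJ}, which has a short proof for
free groups.

\begin{Lemma}
\label{lem:twist}
Let $F$ be a free group, $B=\sum_gB_g\,g$ a full $m\times m$ matrix over $\C F$, and $\sigma\colon F\to\mathrm{GL}(W)$ a finite dimensional representation. Then the
operator $\sum_gB_g\otimes\sigma(g)\otimes g$ on $\C^m\otimes W\otimes\ell^2(F)$ and its adjoint are injective.
\end{Lemma}

\begin{proof}
The formula $\theta(\sum a_gg)=\sum a_g\,\sigma(g)\otimes g$ defines a ring morphism $\C((F))\to\operatorname{End}(W)\otimes\C((F))$. By Theorem~\ref{thm:Linnell}(c), $B$ is
invertible over $\C((F))$, hence so is $\theta(B)$. Thus $\theta(B)$ is full as a matrix over $\C F$, and it is invertible over $\DD(F)\subset\mathcal U(F)$.
\end{proof}

\begin{Proposition}
\label{prop:free}
Free groups satisfy twisted approximation.
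\end{Proposition}

\begin{proof}
We may assume that the free group $F$ has a finite basis. Let $\Xi$ be the union of the basis and its inverses. Fix a Farber sequence of $F$-bundles and an ultrafilter. It suffices
to show that $\pi(B)$ is invertible for every full matrix $B$. Indeed, in that case $\pi$ extends to $\DD(F)$ by Theorem~\ref{thm:Linnell}(c), and $\rk_\omega\circ\pi$ and $\rk^{(2)}$ are two
rank functions on a division ring.

The matrices $\left(\begin{smallmatrix}a+bc&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}a&b\\-c&1\end{smallmatrix}\right)$ differ by elementary operations. By repeating this
move (Higman's trick), which preserves invertibility over both $\DD(F)$ and $\MM$, we may assume that
$$
B=B_1+\sum_{g\in\Xi}B_g\,g,\qquad B_1,B_g\in M_m(\C).
$$

Let $W$ be an $F$-bundle over $\Omega$ and choose any Hermitian metrics on the $W_x$. Let $\mathcal G$ be the Schreier graph of $\Omega$, which has an edge from $x$ to $gx$ for each $g\in\Xi$. The operator
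$$
H=\begin{pmatrix}0&B_W^*\\B_W&0\end{pmatrix}
$$
has the form required in Proposition~\ref{prop:graph}, with $E_x=W_x^{2m}$. The Schreier graph of the diagonal action on $\Omega\times F$ is a finite union of copies of the universal coverings of the
components of $\mathcal G$. The lift of $B_W$ to it is the operator of Lemma~\ref{lem:twist}. Therefore $\ker\widetilde H=0$, and
$$
\frac{\dim\ker B_W}{\dim W}\leq2m\,|\Xi|\Big(\tau_r+\frac1r\Big),
$$
where $\tau_r$ is the proportion of $r$-thin edges. If $e$ is $r$-thin, then two different reduced words of length at most $r$ carry the same point to $t(e)$. So $t(e)$ is fixed by a nontrivial element of length
at most $2r$. Along a Farber sequence, $\tau_r$ thus tends to zero for each $r$. Since $r$ is arbitrary, $\rk_\omega\pi(B)=m$, and $\pi(B)$ is invertible.
\end{proof}

\section{Extensions}
\label{Section:ext}

We start with three lemmas. The first one allows us to add a free generator; it is analogous to the fact that free products of sofic groups are sofic \cite{ES}. The second one explains the role of this generator.

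\begin{Lemma}
\label{lem:freeproduct}
If $\Gamma*\langle z\rangle$ satisfies twisted approximation, with $\langle z\rangle\cong\mathbb Z$, then so does $\Gamma$.
\end{Lemma}

\begin{proof}
Let $W_j$ be a Farber sequence of $\Gamma$-bundles over $\Omega_j$. As free groups are residually finite, there is a finite group $\Phi_j$ with elements $a_x$, for $x\in\Omega_j$, that satisfy no nontrivial relation of
length at most $j$. Make $W_j\otimes\C[\Phi_j]$ a bundle for $\Gamma*\langle z\rangle$ over $\Omega_j\times\Phi_j$ by
$$
\gamma(w\otimes p)=\gamma w\otimes p,\qquad z(w\otimes p)=w\otimes a_xp\qquad\textrm{for }w\in W_{j,x},\ p\in\Phi_j.
$$
Its restriction to $\Gamma$ is a multiple of $W_j$, so we only have to check that these bundles form a Farber sequence. This is clear for the elements of $\Gamma$. Any other element can be written as
$\gamma_0z^{k_1}\gamma_1\dotsm z^{k_m}\gamma_m$, with $m\geq1$, all $k_i\neq0$, and $\gamma_1,\dotsc,\gamma_{m-1}\neq1$. It multiplies the second coordinate of $(x,p)$ by
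$$
a_{x_1}^{k_1}\dotsm a_{x_m}^{k_m},\qquad\textrm{where }x_i=\gamma_i\dotsm\gamma_mx.
$$
Outside a proportion of points $x$ that tends to zero, $x_i\neq x_{i+1}$ for all $i<m$. For those $x$ the word is reduced, hence nontrivial in $\Phi_j$ once $j\geq\sum|k_i|$.
\end{proof}

\begin{Lemma}
\label{lem:simple}
Let $\Gamma^*=\Gamma*\langle z\rangle$ and let $N^*$ be a normal subgroup that contains $z$, such that $\DD(N^*)$ is a division ring. Then the crossed product
$\RR=\bigoplus_{q\in\Gamma^*/N^*}\DD(N^*)\tilde q$ is a simple ring.
\end{Lemma}

\begin{proof}
In a nonzero two-sided ideal, take $x\neq0$ with the least number of nonzero summands. After multiplying by a unit, $x=1+\sum_{q\neq1}c_q\tilde q$ with $c_q\in\DD(N^*)$. As $z\in N^*$, the element $zxz^{-1}-x$ has fewer
summands, so it vanishes. Thus each $c_q\tilde q$ commutes with $z$.

Let $c_q=u|c_q|$ be the polar decomposition, with $u\in\mathcal N(N^*)$. The partial isometry in the polar decomposition of $c_q\tilde q$ is $u\tilde q$, and by uniqueness it commutes with the unitary $z$. Its Fourier coefficients
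therefore form a square summable function on the coset $N^*\tilde q$ that is invariant under conjugation by $z$. The centralizer in $\Gamma^*$ of a nontrivial power of $z$ is $\langle z\rangle\subset N^*$, so all the orbits in this
coset are infinite. Hence $u=0$ and $c_q=0$ for every $q\neq1$. The ideal contains $x=1$.
\end{proof}

The third lemma is a particular case of a result of Jaikin-Zapirain and L\'opez-\'Alvarez on simple Noetherian rings \cite[Proposition~4.2]{JL}. We include a proof.

\begin{Lemma}
\label{lem:unique}
Let $\RR$ be a crossed product of a division ring $D$ with a finite or infinite cyclic group. If $\RR$ is simple, then any two rank functions on $\RR$ are equal.
\end{Lemma}

\begin{proof}
Fix a rank function. If a left module $E$ is presented by a matrix $A$ with $n$ columns, then $\nu(E)=n-\rk A$ does not depend on the presentation, since it is unchanged by adding redundant generators or relations. It is nonnegative,
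additive for direct sums, and at most $1$ on cyclic modules.

If the group is finite, then $\RR$ is simple Artinian. Every finitely generated module is a multiple of the simple module, so $\nu$ is determined by $\nu(\RR)=1$.

Otherwise $\RR$ is a ring of skew Laurent polynomials over $D$. It has a Euclidean algorithm on both sides, so every matrix is equivalent to a diagonal one, and it suffices to show that nonzero elements have rank $1$. Because
$\rk(pp')\geq\rk p+\rk p'-1$, we may restrict to an irreducible $p$. Then $E=\RR/\RR p$ is a simple module, of finite dimension over $D$. It is faithful, as $\RR$ is simple.

We claim that $E^n$ is cyclic for every $n$. Suppose that $u$ generates $E^n$. As $\RR$ has infinite dimension over $D$, some $c\neq0$ satisfies $cu=0$. Choose $w\in E$ with $cw\neq0$. The submodule of $E^n\oplus E$ generated by $(u,w)$
contains $(0,cw)$, hence $0\oplus E$, and it projects onto $E^n$. This proves the claim. Thus $n\,\nu(E)\leq1$ for every $n$, and $\rk p=1-\nu(E)=1$.
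\end{proof}

\begin{Proposition}
\label{prop:extension}
Let $N\in\mathcal C$ be a torsion free normal subgroup of $\Gamma$, with $Q=\Gamma/N$ finite or infinite cyclic. If $N*F$ satisfies twisted approximation for every free group $F$, then so does $\Gamma*F$ for every free group $F$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:freeproduct} it is enough to treat $\Gamma^*=\Gamma*F*\langle z\rangle$. Let $N^*$ be the kernel of the projection $\Gamma^*\to Q$ that is trivial on $F*\langle z\rangle$. It is the free product of $N$ and of conjugates of
$F*\langle z\rangle$, one for each element of $Q$. Hence $N^*$ is torsion free, belongs to $\mathcal C$, and satisfies twisted approximation.

Fix a Farber sequence of $\Gamma^*$-bundles and an ultrafilter, and let $\pi\colon\C\Gamma^*\to\MM$ be the associated morphism. The restrictions to $N^*$ form a Farber sequence too. By Lemma~\ref{lem:extend}, $\pi|_{\C N^*}$ extends to $\DD(N^*)$.
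For $g\in\Gamma^*$, the morphisms
$$
x\mapsto\pi(gxg^{-1})\qquad\textrm{ and }\qquad x\mapsto\pi(g)\pi(x)\pi(g)^{-1}
$$
agree on a division subring that contains $\C N^*$, that is, on all of $\DD(N^*)$. It follows that $\pi$ extends to the crossed product
$$
\C\Gamma^*\subset\RR=\bigoplus_{q\in Q}\DD(N^*)\tilde q\subset\mathcal U(\Gamma^*).
$$
Now $\rk_\omega\circ\pi$ and $\rk^{(2)}$ are two rank functions on $\RR$. They are equal by Lemmas~\ref{lem:simple} and~\ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider the class of those $\Gamma\in\mathcal C$ such that either $\Gamma$ has torsion, or $\Gamma*F$ satisfies twisted approximation for every free group $F$. It contains the free groups, by Proposition~\ref{prop:free}. It is closed under directed unions
and, by Proposition~\ref{prop:extension}, under extensions with finite or infinite cyclic quotient. So it is all of $\mathcal C$. Finally, if $\Gamma\in\mathcal C$ is virtually torsion free, apply Proposition~\ref{prop:extension} to a torsion free normal subgroup of
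finite index, and take $F$ trivial.
\end{proof}

\section{Representations of orbifolds}
\label{Section:orbifolds}

\subsection{Dimensions two and three}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\Gamma=\pi_1(\OO)$ and $\Gamma_j=\pi_1(\OO_j)$. As $\OO$ is finitely covered by a compact orientable aspherical manifold of dimension two or three, $\Gamma$ satisfies the hypothesis of Corollary~\ref{cor:betti}. The $L^2$-Betti numbers of this manifold
vanish outside degree one; in dimension three this is the theorem of Lott and L\"uck \cite{LL}, together with geometrization. Hence the same holds for $\Gamma$, and $b_1^{(2)}(\Gamma)=-\chi(\OO)$.

The induced representations $W_j=\C\Gamma\otimes_{\C\Gamma_j}V_j$ form a Farber sequence of $\Gamma$-bundles over $\Gamma/\Gamma_j$, of dimension $d_j\dim V_j$. By Shapiro's lemma $H^i(\Gamma_j,V_j)\cong H^i(\Gamma,W_j)$, and we apply Corollary~\ref{cor:betti}.
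\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim} and Corollary~\ref{cor:dense}]
As $\Gamma$ is infinite, $d_j\to\infty$. Theorem~\ref{thm:main} holds for every choice of the $V_j$, so the convergence is uniform in the local system. In addition, $\dim Z^1(\Gamma_j,V)$ and $\dim H^1(\Gamma_j,V)$ differ by at most $\dim V$. Hence $\Gamma_j$ is of type
$(a_j,b_j)$ with
$$
a_j=-\chi(\OO)\,d_j\qquad\textrm{ and }\qquad b_j=o(d_j).
$$
By Schreier's formula, $\Gamma_j$ is generated by $k_j=O(d_j)$ elements. If $\chi(\OO)=0$, then the upper bounds in Proposition~\ref{prop:type} prove the theorem. If $\chi(\OO)<0$, then $k_j(3b_j+1)/a_j=o(d_j)$, and we use the lower bounds as well. In that case, for a fixed $G$ we
have $a_j>(3b_j+1)\dim G$ when $j$ is large, so the corollary follows from Proposition~\ref{prop:type}(c).
\end{proof}

On the canonical component, the restriction to the boundary is locally injective at the holonomy \cite{Porti}. This has an asymptotic version at every representation:

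\begin{Remark}
If $\OO$ is an orientable 3-orbifold, then the kernel of $H^1(\OO_j,V_j)\to H^1(\partial\OO_j,V_j)$ has dimension $o(d_j)\dim V_j$. Indeed, it is a quotient of $H^1(\OO_j,\partial\OO_j;V_j)$, which is dual to $H^2(\OO_j,V_j^*)$.
\end{Remark}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
By \eqref{eqn:obstruction}, it suffices to prove that $\dim Z^1(\pi_1(M),V)\leq\varepsilon\operatorname{vol}(M)\dim V$. Suppose that this fails for local systems $V_j$ on coverings $M_j\to N_j$ of degree $d_j$, where $\operatorname{vol}(N_j)\leq v$ and the injectivity radius of $M_j$
tends to infinity. We apply the J{\o}rgensen--Thurston theorem \cite[Chapter~E]{BP}. After passing to a subsequence, there are a hyperbolic manifold $N$ of finite volume and epimorphisms
$$
\rho_j\colon\pi_1(N)\to\pi_1(N_j)\subset\mathrm{PSL}(2,\C)
$$
that converge to the holonomy of $N$. For $\gamma\neq1$ and $j$ large, $\rho_j(\gamma)$ is nontrivial and has bounded translation length, so none of its conjugates lies in $\pi_1(M_j)$. Therefore the subgroups $\Gamma_j=\rho_j^{-1}(\pi_1(M_j))$ form a Farber sequence of $\pi_1(N)$, of index $d_j$.
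By Theorem~\ref{thm:main},
$$
\dim Z^1(\pi_1(M_j),V_j)\leq\dim Z^1(\Gamma_j,V_j)=o(d_j)\dim V_j.
$$
The volumes of hyperbolic 3-manifolds are bounded below, so $d_j=O(\operatorname{vol}M_j)$ and we get a contradiction.
\end{proof}

\subsection{Arithmetic orbifolds of higher dimension}

Let $q$ be a quadratic form over a totally real number field $k$, of signature $(n,1)$ at one real place and definite at the others. A lattice is arithmetic \emph{of simplest type} if, up to conjugacy, it is commensurable with the group of integral points of such an $\mathrm{SO}(q)$.

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
By Shapiro's lemma and \eqref{eqn:obstruction}, it suffices to show that $\dim H^1(\Gamma,W_j)=o(\dim W_j)$ for every Farber sequence of $\Gamma$-bundles. We call a sequence of vector spaces \emph{negligible} if their dimension is $o(\dim W_j)$. Restriction to a finite index subgroup is injective in
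cohomology. So we may assume that $\Gamma$ is torsion free and consists of integral points of the identity component of $\mathrm{SO}(q)$.

Let $E\subset k^{n+1}$ be a subspace of signature $(m,1)$ with $m\geq2$. By the theorem of Borel and Harish-Chandra, the subgroup $\Gamma_E$ of elements that act trivially on $E^\perp$ is a lattice in $\mathrm{SO}(m,1)$. Taking $m=2$, we find a hyperbolic element $g\in\Gamma$ that acts trivially on the orthogonal
complement of a plane $E_0\subset k^{n+1}$ of signature $(1,1)$. By Corollary~\ref{cor:betti} for $\mathbb Z$, the space $H^1(\langle g\rangle,W_j)$ is negligible, and so is the space of invariants $W_j^h$, for each $h\in\Gamma\setminus\{1\}$. Hence it is enough to prove that
$$
Z_j=\{u\in Z^1(\Gamma,W_j)\mid u(g)=0\}
$$
is negligible.

Fix $\gamma\in\Gamma$ and put $h=\gamma g\gamma^{-1}$. As $n\geq3$, the sum $E_0+\gamma E_0$ lies in a subspace $E\subset k^{n+1}$ of dimension four, which necessarily has signature $(3,1)$. Then $\Gamma_E$ is the fundamental group of a hyperbolic 3-manifold of finite volume, and it contains $g$ and $h$. The restrictions to
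$\Gamma_E$ of the elements of $Z_j$ form a space of dimension at most
$$
\dim H^1(\Gamma_E,W_j)+\dim W_j^g,
$$
which is negligible by Corollary~\ref{cor:betti}. If $u\in Z_j$ vanishes on $\Gamma_E$, then $0=u(h)=(1-h)u(\gamma)$, so $u(\gamma)\in W_j^h$. It follows that $\{u(\gamma)\mid u\in Z_j\}$ is negligible. We conclude by letting $\gamma$ run over a finite generating set of $\Gamma$.
\end{proof}

\begin{Remark}
For a closed orientable arithmetic hyperbolic 4-manifold $M$ of simplest type, Theorem~\ref{thm:arith}, Poincar\'e duality and the Euler characteristic give approximation in every degree: the normalized twisted Betti numbers tend to $\chi(M)$ in degree two and to zero in the other degrees.
\end{Remark}

\section{Examples}
\label{Section:examples}

\begin{Example}
Let $\Gamma$ be a Bianchi group. For a prime ideal $\mathfrak p$ of norm $N(\mathfrak p)$, let $\Gamma_0(\mathfrak p)$ be the stabilizer of a point of the projective line over the residue field. A nontrivial element of $\Gamma$ fixes at most two points of this line, for all but finitely many $\mathfrak p$. So these subgroups form a
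Farber sequence, and
$$
\sup_{n\geq2}\frac{\dim X(\Gamma_0(\mathfrak p),\mathrm{SL}(n,\C))}{n^2-1}=o(N(\mathfrak p)).
$$
For the modular group, whose orbifold has Euler characteristic $-1/6$, every component of $X(\Gamma_0(p),G)$ has instead dimension $(\frac16+o(1))\,p\dim G$.
\end{Example}

In the last two examples $\Gamma$ is the group of the figure eight knot. Through a Seifert fibered Dehn filling it surjects onto the group of the turnover $S^2(3,3,4)$, whose Euler characteristic is $-1/12$. This is the source of the components with dimension of order $n^2/12$ in \cite{Porti}.

\begin{Example}
The Farber condition cannot be omitted. Let $\Gamma_j<\Gamma$ be the preimages of a Farber sequence of $\pi_1(S^2(3,3,4))$. Although the knot exterior has zero Euler characteristic, Theorem~\ref{thm:dim} for the turnover gives
$$
\dim X(\Gamma_j,G)\geq\Big(\frac1{12}-o(1)\Big)d_j\dim G.
$$
\end{Example}

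\begin{Example}
The error $o(d_j)$ in Theorem~\ref{thm:dim} cannot be replaced by any given function $f(d)=o(d)$. Choose a chain of finite index normal subgroups $N_j<\Gamma$, with trivial intersection, whose images in $\pi_1(S^2(3,3,4))$ are surface groups. Each $N_j$ surjects onto a free group of rank two. Let $\Gamma_j<N_j$ be the preimage of a subgroup
of index $m_j$, which is free of rank $m_j+1$. The $\Gamma_j$ form a Farber sequence, of index $d_j=m_j[\Gamma:N_j]$, and
$$
\dim X(\Gamma_j,G)\geq m_j\dim G\geq f(d_j)\dim G
$$
when $m_j$ is chosen large enough.
\end{Example}

\end{document}
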